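\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Ocal}{\mathcal{O}}

\begin{document}

\title{On the rational case of the four exponentials conjecture for well approximable ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $a,b$ be multiplicatively independent positive rational numbers. It is conjectured that $a^t$ and $b^t$ are never both rational when $t$ is irrational. We prove this for all real $t$ with irrationality exponent larger than $2$; previous results required an exponent larger than $3$. More precisely, we show that any counterexample satisfies an inequality of Roth--Ridout type. It follows that either $\log 3/\log 2$ has irrationality exponent $2$, or $2^t$ and $3^t$ are both rational only for integers $t$. The conjecture itself remains open. The proof uses an interpolation determinant on a group of rank two.
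\end{abstract}

\maketitle

\section{Introduction}

\subsection{Simultaneous rational powers}
In 1944, Alaoglu and Erd\H{o}s \cite{AE} asked whether $p^t$ and $q^t$ can both be rational when $p,q$ are different primes and $t$ is not an integer. The question is open even for the primes $2$ and $3$. A negative answer is predicted by the following conjecture of Schneider, Lang and Ramachandra \cite{Schneider, Lang, Rama}.

\begin{conjecture}[Four exponentials conjecture]\label{Conj4}
Let $\tau\in\C-\Q$ and let $y_1,y_2\in \C$ be linearly independent over $\Q$. Then at least one of the numbers
\begin{equation}\label{EqnFour}
e^{y_1},\quad e^{y_2},\quad e^{\tau y_1},\quad e^{\tau y_2}
\end{equation}
is transcendental.
\end{conjecture}

By the \emph{rational case} of the conjecture we mean the assertion that these four numbers are not all rational. We do not prove the rational case in full. We prove it for every real $\tau$ that has rational approximations better, by an arbitrarily small power of the denominator, than those supplied by Dirichlet's theorem. Weaker approximations suffice if their numerators and denominators have large factors composed of a fixed set of primes.

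\subsection{An inequality of Roth--Ridout type}
For a real irrational number $\tau$, let $\mu(\tau)$ be its irrationality exponent, that is, the supremum of the numbers $\mu$ for which $|\tau-p/q|<q^{-\mu}$ has infinitely many solutions $p/q\in \Q$. Dirichlet's theorem gives $\mu(\tau)\ge 2$. For a finite set of primes $S$ and an integer $k\ne 0$ we put $[k]_S=\prod_{\ell\in S}\ell^{v_\ell(k)}$. We prove:

\begin{theorem}\label{ThmMain}
Let $F\subseteq \C$ be $\Q$ or an imaginary quadratic field. Let $\tau$ be a real irrational number and let $y_1,y_2\in\C$ be linearly independent over $\Q$. Suppose that the four numbers \eqref{EqnFour} belong to $F$. Then, for every finite set of primes $S$ and every $\epsilon>0$, only finitely many pairs of coprime integers $p\neq 0$, $q\ge 1$ satisfy
\begin{equation}\label{EqnMain}
\left|\tau-\frac{p}{q}\right|\le \frac{[pq]_S^{1/2}}{q^{2+\epsilon}}.
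\end{equation}
In particular, $\mu(\tau)=2$.
\end{theorem}

The finiteness statement is not effective.

\subsection{Application: The question of Alaoglu and Erd\H{o}s}
In the next three statements, $a$ and $b$ are multiplicatively independent positive rational numbers.

\begin{corollary}\label{CoroPowers}
If $t$ is a real irrational number with $\mu(t)>2$, then $a^t$ and $b^t$ are not both rational.
\end{corollary}

The factor $[pq]_S^{1/2}$ allows us to use approximations of exponent below $2$.

\begin{corollary}\label{CoroGaps}
Let $g\ge 2$ be an integer and let $t=\sum_{k\ge 1}c_kg^{-n_k}$, where $c_k\in\{1,\dots,g-1\}$ and $n_1<n_2<\cdots$ are positive integers with $\limsup_k n_{k+1}/n_k>3/2$. Then $a^t$ and $b^t$ are not both rational.
\end{corollary}

One can also place the approximation hypothesis on the bases, and then the conclusion covers all exponents. This relates the question of Alaoglu and Erd\H{o}s to another open problem, the determination of $\mu(\log b/\log a)$.

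\begin{corollary}\label{CoroDichotomy}
At least one of the following assertions is true:
\begin{itemize}
\item[(i)] $\mu(\log b/\log a)=2$.
\item[(ii)] For every $t\in\C-\Q$, the numbers $a^t$ and $b^t$ are not both rational.
\end{itemize}
\end{corollary}

Of course, both assertions are expected to be true.

\subsection{Comparison with earlier results}
The six exponentials theorem of Siegel, Lang and Ramachandra \cite{Lang, Rama} gives the conclusion of Conjecture \ref{Conj4} when there are three independent numbers $y_j$ instead of two. Work of Brownawell \cite{Brownawell} and Waldschmidt \cite{Wald73} gives the conjecture when $\Q(\tau,y_1,y_2)$ has transcendence degree $1$. See \cite{WaldBook} for an account of these results.

Under approximation hypotheses on $t$, the available results come from linear forms in two logarithms and use a single base $a\ne 1$. Baker's theory \cite{Baker} shows that $a^t$ is transcendental when $t$ is a Liouville number. In 2026, OpenAI \cite{OAI} proved $\mu(\pi)=2$ by a new determinant method, which was extended to logarithms of rational numbers in \cite{LJZ, Chud}. In particular, Corollary 1.2 of Chudnovsky \cite{Chud} shows that an irrational quotient of logarithms of positive rational numbers has irrationality exponent at most $3$. This gives Corollary \ref{CoroPowers} when $\mu(t)>3$.

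By Jarn\'ik's theorem \cite{Jarnik}, the numbers with $\mu(t)>3$ form a set of Hausdorff dimension $2/3$, while those with $\mu(t)>2$ form a set of dimension $1$. Both sets have Lebesgue measure zero. Lowering the threshold $2$ in Corollary \ref{CoroPowers} by any amount would answer the question of Alaoglu and Erd\H{o}s completely.

\subsection{About the proofs}
We use an interpolation determinant in the sense of Laurent \cite{Laurent}. Its general design comes from \cite{OAI}: there is one additive variable for each rational approximation, the weights of these variables are widely separated, logarithms are truncated to control denominators, and smallness comes from repetitions among Taylor coefficients. The version with two multiplicative variables is due to Chudnovsky. His interpolation theorem, stated below as Theorem \ref{ThmInterp}, is the only deep result that we quote.

To this scheme we add two ingredients. First, as in the proof of the six exponentials theorem, we interpolate on a group of higher rank contained in the curve $z\mapsto (e^z,e^{\tau z})$. Secondly, we regard the determinant as a polynomial in the numerators and denominators of the approximations, and we show that all its monomials have large weighted degree in each of these two sets of variables. This produces divisibility at the primes of $S$, as in Ridout's extension \cite{Ridout} of Roth's theorem.

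The determinant is constructed in Section \ref{SecDet} and estimated in Sections \ref{SecLower} and \ref{SecUpper}. The results stated above are deduced in Section \ref{SecEnd}.

\section{Preliminaries}

\subsection{Notation}
We let $\N=\{0,1,2,\dots\}$. For multi-indices we write $|\gamma|=\sum_i\gamma_i$, $w\cdot\gamma=\sum_i w_i\gamma_i$ and $\binom{\gamma}{\beta}=\prod_i\binom{\gamma_i}{\beta_i}$. A term containing $\binom{\gamma}{\beta}$ is understood to be $0$ unless $\gamma\ge \beta$ in each coordinate. We use variables $t=(t_0,t_1)$ and put
$$
L_j=\log(1+t_j),\qquad (1+t)^h=(1+t_0)^{h_0}(1+t_1)^{h_1}\quad\text{for } h\in\N^2.
$$
The coefficient of $t^\lambda$ in a power series $f$ is denoted by $[t^\lambda]f$.

\subsection{Interpolation}
The next result is the case $k=1$ of Theorem 1.4 in \cite{Chud}, with the definitions of Section 3 of that paper written out and with the additive coordinates of the centers equal to $0$.

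\begin{theorem}[Chudnovsky]\label{ThmInterp}
Let $m\ge 2$ and $K\ge 1$ be integers, and let $\omega,v,\theta,\sigma$ be positive rational numbers such that
\begin{equation}\label{EqnMargins}
\begin{gathered}
(1+3\sigma)\theta<1,\qquad (1+3\sigma)^{m+2}K(\omega/v)^2\theta^m<1,\\
(1+3\sigma)^{m+1}(\omega/v)\theta^{m-1}<1,\qquad 4(m+3)/\sigma<\omega/v.
\end{gathered}
\end{equation}
There are functions $T_1,\dots,T_m$, depending only on these data, with the following property.

Let $w_1,\dots,w_m$ be positive rational numbers with $w_i>T_i(w_1,\dots,w_{i-1})$ for each $i$. Let $r_i=p_i/q_i$, for $1\le i\le m$, be distinct rational numbers in lowest terms. Let $\Sigma\subseteq(\C^\times)^2$ be a set of $K$ points on which each of the characters $Y_1^{q_i}Y_0^{-p_i}$ is injective. For $H>0$, consider the polynomials spanned by the monomials
$$
Y_0^{h_0}Y_1^{h_1}X_1^{\gamma_1}\cdots X_m^{\gamma_m}\quad\text{with}\quad \omega|h|+w\cdot\gamma\le H.
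$$
For each $(c_0,c_1)\in\Sigma$ make the substitution
$$
Y_j\mapsto c_j(1+t_j),\qquad X_i\mapsto u_i+L_1-r_iL_0,
$$
and record the coefficients of the monomials $t^\lambda u^\beta$ with $v|\lambda|+w\cdot\beta/\theta<H$. Then the linear map that records these coefficients at all points of $\Sigma$ is surjective for arbitrarily large integers $H$.
\end{theorem}

\subsection{Lattice points in a simplex}
Let $a_1,\dots,a_d$ be positive real numbers. As $H\to\infty$, the number of $x\in\N^d$ with $a\cdot x\le H$ is asymptotic to $H^d/(d!\,a_1\cdots a_d)$, and the average of $a_ix_i/H$ over these points tends to $1/(d+1)$. This follows by comparison with the volume and the centroid of a simplex. The same holds for the strict inequality $a\cdot x<H$.

\section{Construction of the determinant}\label{SecDet}

We keep the hypotheses of Theorem \ref{ThmMain} and assume, for a contradiction, that \eqref{EqnMain} has infinitely many solutions. The constants $C_1,C_2,\dots$ below depend only on $\tau,y_1,y_2$.

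\subsection{The approximations}\label{SecApprox}
A solution $r=p/q$ of \eqref{EqnMain} satisfies $|\tau-r|\le |r|^{1/2}q^{-1-\epsilon}$. Hence $r$ is bounded, so that along the solutions we have $q\to\infty$ and $|q\tau-p|\to 0$.

Pass to a subsequence on which $v_\ell(p)\log\ell/\log q$ and $v_\ell(q)\log\ell/\log q$ converge for all $\ell\in S$. If $\kappa_0\in[0,2]$ is the sum of all these limits, then $|\tau-p/q|\le q^{-\mu_0+o(1)}$ with $\mu_0=2+\epsilon-\kappa_0/2$. Note that $\mu_0/2+\kappa_0/4=1+\epsilon/2$. Slightly decreasing $\mu_0$ and the non-zero limits, we obtain numbers $\mu>0$ and $\kappa'_\ell,\kappa''_\ell\ge 0$ with
\begin{equation}\label{EqnExcess}
\frac{\mu}{2}+\frac{\kappa}{4}>1,\qquad\text{where}\quad \kappa=\sum_{\ell\in S}(\kappa'_\ell+\kappa''_\ell),
\end{equation}
and infinitely many solutions $p/q$ which, with $w=\lceil\log q\rceil$, satisfy
\begin{equation}\label{EqnGood}
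|\tau-p/q|\le e^{-\mu w},\qquad v_\ell(p)\log\ell\ge\kappa'_\ell w,\qquad v_\ell(q)\log \ell\ge \kappa''_\ell w\qquad(\ell\in S).
\end{equation}

\subsection{The parameters}\label{SecParam}
We make the following choices, in this order.

\medskip
\noindent (a) As $\theta\to1^-$, the quotient of $\mu(\theta^{1/2}-\theta)+\kappa(\theta^{3/4}-\theta)$ by $1-\theta$ tends to $\mu/2+\kappa/4$. By \eqref{EqnExcess} we can therefore fix a rational number $\theta\in(1/2,1)$ and then a real number $\rho\in (1,\theta^{-1/4})$, close to $\theta^{-1/4}$, such that
\begin{equation}\label{EqnEta}
\eta:=\mu\theta(\rho^2-1)+\kappa\theta(\rho-1)-(1-\theta)>0.
\end{equation}
Fix $s$ with $\rho<s<\theta^{-1/4}$ and a rational number $\sigma>0$ with $(1+3\sigma)s^4\theta<1$.

\medskip
\noindent (b) Let $v\ge 2$ be any integer.

\medskip
\noindent (c) For an integer $m$ put
$$
n=\lceil s^m\rceil,\qquad K=n^2,\qquad \omega=vn.
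$$
Since $s>1$ and $(1+3\sigma)s^4\theta<1$, the conditions \eqref{EqnMargins} hold for all large $m$. Since $\rho<s$, we can fix such an $m$ for which, in addition,
\begin{equation}\label{EqnM}
\frac{3}{m+3}<\frac1v,\qquad (m+2)^2\,\frac{\rho^m}{n}<\frac1v,\qquad 2\mu v(m+2)^2\,\frac{\rho^{2m}}{n^2}<\frac1v.
\end{equation}

\medskip
\noindent (d) Choose successively distinct fractions $r_i=p_i/q_i$, for $1\le i\le m$, among those of Paragraph \ref{SecApprox}. We take $q_i$ so large that the weights $w_i=\lceil\log q_i\rceil$ satisfy
\begin{equation}\label{EqnW}
w_i>T_i(w_1,\dots,w_{i-1}),\qquad w_i\ge v,\qquad n(|y_1|+|y_2|)\,|q_i\tau-p_i|<2\pi.
\end{equation}
From now on $w=(w_1,\dots,w_m)$, and similarly for $p$, $q$ and $r$.

\medskip
The last parameter $H$ will tend to infinity while all the others remain fixed.

\subsection{The matrix}
For $a=(a_1,a_2)\in\{0,\dots,n-1\}^2$ put
$$
z_a=a_1y_1+a_2y_2,\qquad c_a=(e^{z_a},e^{\tau z_a})\in (F^\times)^2.
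$$
The character $Y_1^{q_i}Y_0^{-p_i}$ takes the value $\exp((q_i\tau-p_i)z_a)$ at $c_a$. The numbers $z_a$ are distinct and $q_i\tau\ne p_i$, so these $n^2$ values are distinct by \eqref{EqnW}. Thus Theorem \ref{ThmInterp} applies to the set of points $c_a$. We only consider values of $H$ for which it gives surjectivity.

Let $P=(P_1,\dots,P_m)$ and $Q=(Q_1,\dots,Q_m)$ be indeterminates. Consider the matrix with rows indexed by the triples $(a,\lambda,\beta)$, where $\lambda\in\N^2$, $\beta\in\N^m$ and $v|\lambda|+w\cdot\beta/\theta<H$, with columns indexed by the pairs $(h,\gamma)\in\N^2\times\N^m$ such that $vn|h|+w\cdot\gamma\le H$, and with entries
\begin{equation}\label{EqnEntry}
c_a^h\binom{\gamma}{\beta}\,[t^\lambda]\left((1+t)^h\prod_{i=1}^m(Q_iL_1-P_iL_0)^{\gamma_i-\beta_i}\right)\in F[P,Q].
\end{equation}
Equivalently, the entry is the coefficient of $t^\lambda u^\beta$ in
\begin{equation}\label{EqnSeries}
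c_a^h(1+t)^h\prod_{i=1}^m(u_i+Q_iL_1-P_iL_0)^{\gamma_i}.
\end{equation}
Let $N$ be the number of rows. At $(P,Q)=(r,\mathbf 1)$ this is the matrix of the map in Theorem \ref{ThmInterp}. Hence we can select $N$ columns whose determinant $\Delta(P,Q)\in F[P,Q]$ satisfies $\Delta(r,\mathbf 1)\ne 0$. In what follows, rows are regarded as functions on these $N$ columns.

By \eqref{EqnEntry}, the polynomial $\Delta$ is homogeneous in $(P_i,Q_i)$ of degree
$$
d_i=\sum_{\text{columns}}\gamma_i-\sum_{\text{rows}}\beta_i\ge 0.
$$
Writing $B=\sum_{\text{rows}}w\cdot\beta$, we get
\begin{equation}\label{EqnDegree}
w\cdot d\le NH-B,\qquad \Delta(p,q)=q_1^{d_1}\cdots q_m^{d_m}\,\Delta(r,\mathbf 1)\neq 0.
\end{equation}
We also note that all row and column indices satisfy
\begin{equation}\label{EqnSizes}
|\lambda|\le H/v,\qquad n|h|\le H/v,\qquad |\gamma|\le H/v.
\end{equation}

\subsection{Counting}
Counting lattice points in a simplex of dimension $m+2$ gives
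$$
N\sim\frac{n^2\theta^mH^{m+2}}{(m+2)!\,v^2\,w_1\cdots w_m},\qquad \frac{B}{NH}\to\frac{m\theta}{m+3}.
$$
By \eqref{EqnM}, for large $H$ we have
\begin{equation}\label{EqnB}
(\theta-1/v)NH\le B\le\theta NH.
\end{equation}
For $x>0$ let $M(x)$ be the number of $\delta\in\N^m$ with $w\cdot\delta\le xH$. The same count in dimension $m$ shows that, for fixed $x$,
\begin{equation}\label{EqnCount}
\lim_{H\to\infty}\frac{H^2M(x)}{N}=(m+1)(m+2)\,\frac{v^2}{n^2}\left(\frac{x}{\theta}\right)^m.
\end{equation}

\section{The arithmetic lower bound}\label{SecLower}

\subsection{Denominators}
The following lemma uses the truncation of logarithms from \cite{OAI, Chud}.

\begin{lemma}\label{LemmaDen}
There is a positive integer $D$ with $D\Delta\in\Ocal_F[P,Q]$ and $\log D\le C_1NH/v$.
\end{lemma}

\begin{proof}
Put $k_i=\lceil w_i/(\theta v)\rceil$. As $w_i\ge v$ and $1/2<\theta<1$, we have $k_i\le 4w_i/v$. Let $L_{j,i}$ be the Taylor polynomial of $L_j$ of degree $k_i$. We claim that $\Delta$ does not change if $L_0,L_1$ are replaced by $L_{0,i},L_{1,i}$ in the $i$-th factor of \eqref{EqnSeries}, for every $i$.

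Give the weight $v$ to $t_0,t_1$ and the weight $w_i/\theta$ to $u_i$. Let $A$ be the quotient of $F[P,Q][[t,u]]$ by the ideal generated by the monomials of weight at least $H$. It is a free $F[P,Q]$-module on the remaining monomials $t^\lambda u^\beta$. Consider the substitution that fixes $t_0,t_1$ and maps
$$
u_i\mapsto u_i+Q_i(L_1-L_{1,i})-P_i(L_0-L_{0,i}).
$$
The terms added to $u_i$ have weight at least $vk_i\ge w_i/\theta$, so the substitution defines an endomorphism of $A$. It sends $t^\lambda u^\beta$ to itself plus terms of smaller total degree in $u$, and hence has determinant $1$. It transforms the truncated version of \eqref{EqnSeries} into \eqref{EqnSeries}. Applying it to the block of rows belonging to each $a$ proves the claim.

Let $D_i=\operatorname{lcm}(1,\dots,k_i)$, so that $D_i\le 3^{k_i}$ by \cite{Hanson}. Let $D_0$ be the least positive integer whose products with the four numbers \eqref{EqnFour} are in $\Ocal_F$. The truncated version of \eqref{EqnEntry} becomes integral after multiplication by $D_0^{2n|h|}\prod_{i\ge 1} D_i^{\gamma_i-\beta_i}$. Expanding the determinant, we see that one can take
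$$
D=\prod_{\text{columns}}D_0^{2n|h|}\cdot\prod_{i=1}^mD_i^{d_i}.
$$
By \eqref{EqnDegree} and \eqref{EqnSizes} we have $\log D\le(2\log D_0+4\log 3)NH/v$.
\end{proof}

\subsection{The monomials of the determinant}

\begin{lemma}\label{LemmaMon}
For large $H$, every monomial $P^eQ^f$ occurring in $\Delta$ satisfies
$$
\min\{w\cdot e,\ w\cdot f\}\ge\bigl(\theta(\rho-1)-1/v\bigr)NH.
$$
\end{lemma}

\begin{proof}
In \eqref{EqnSeries} we expand
$$
\prod_i(u_i+Q_iL_1-P_iL_0)^{\gamma_i}=\sum_{\delta}\binom{\gamma}{\delta}Q^{\gamma-\delta}L_1^{|\gamma-\delta|}\prod_i(u_i-P_iL_0)^{\delta_i}.
$$
For $\delta\in\N^m$, an index $a$, and integers $0\le j\le H/v$ and $0\le k\le H/(vn)$, define a row vector $U_{\delta,a,j,k}$ as follows. Its value at the column $(h,\gamma)$ is $0$ if $h_0\ne k$, and otherwise it is
$$
c_a^h\binom{\gamma}{\delta}Q^{\gamma-\delta}\,[t_1^j]\left((1+t_1)^{h_1}L_1^{|\gamma-\delta|}\right).
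$$
These vectors do not involve $P$. Since $L_0$ depends only on $t_0$ and $L_1$ only on $t_1$, the row $(a,\lambda,\beta)$ of our matrix equals
$$
\sum_{\delta\ge\beta}\ \sum_k\ (-P)^{\delta-\beta}\binom{\delta}{\beta}\,[t_0^{\lambda_0}]\left((1+t_0)^kL_0^{|\delta-\beta|}\right)\cdot U_{\delta,a,\lambda_1,k}.
$$
Expand $\Delta$ by multilinearity in the rows. A term of the expansion selects a label $(\delta,a,j,k)$ for each row, and it vanishes unless the $N$ labels are distinct. It is a polynomial in $Q$ times $P^e$, where $e=\sum_{\text{rows}}(\delta-\beta)$.

The number of labels with $w\cdot\delta\le\theta\rho H$ is at most
$$
n^2\left(\frac Hv+1\right)\left(\frac{H}{vn}+1\right)M(\theta\rho).
$$
By \eqref{EqnCount} this is asymptotic to $N(m+1)(m+2)\rho^m/n$, so by \eqref{EqnM} it is at most $N/v$ for large $H$. Therefore, in a non-zero term, at least $(1-1/v)N$ rows have $w\cdot\delta>\theta\rho H$. Using \eqref{EqnB} and $\theta\rho<1$ we obtain
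$$
w\cdot e\ge(1-1/v)\theta\rho NH-B\ge\bigl(\theta(\rho-1)-1/v\bigr)NH.
$$
The bound for $w\cdot f$ follows in the same way, after exchanging the roles of $(-P,t_0,h_0,\lambda_0)$ and $(Q,t_1,h_1,\lambda_1)$.
\end{proof}

\subsection{Divisibility}

\begin{lemma}\label{LemmaLower}
For large $H$ we have
$$
\frac{\log|\Delta(p,q)|}{NH}\ge\kappa\theta(\rho-1)-\frac{\kappa+C_1}{v}.
$$
\end{lemma}

\begin{proof}
Let $G$ be the right-hand side of the inequality in Lemma \ref{LemmaMon}. By that lemma and \eqref{EqnGood}, for each monomial $P^eQ^f$ of $\Delta$ and each $\ell\in S$ we have
$$
v_\ell(p^eq^f)\log\ell\ge\kappa'_\ell\,w\cdot e+\kappa''_\ell\,w\cdot f\ge(\kappa'_\ell+\kappa''_\ell)G.
$$
So the integers $p^eq^f$ have a common divisor $Z\ge \exp(\kappa G)$. By Lemma \ref{LemmaDen} and \eqref{EqnDegree}, the number $D\Delta(p,q)/Z$ is a non-zero element of $\Ocal_F$. As $F$ is $\Q$ or imaginary quadratic, its absolute value is at least $1$. Hence $\log|\Delta(p,q)|\ge\kappa G-\log D$, which gives the result.
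\end{proof}

\section{The analytic upper bound}\label{SecUpper}

\subsection{Expansion along the curve}
We now use that all the points $c_a$ lie on the curve $z\mapsto(e^z,e^{\tau z})$. This lets us expand the rows in terms of vectors that do not depend on $a$. Let $\Lambda$ be the set of triples $(\delta,j,k)\in\N^m\times\N\times\N$ with $w\cdot\delta\le H$ and $j\le H/v$.

\begin{lemma}\label{LemmaRows}
There are row vectors $V_{\delta,j,k}$, for $(\delta,j,k)\in\Lambda$, with entries bounded in absolute value by $\exp(C_2H/v)$ and with the following property. At $(P,Q)=(r,\mathbf 1)$, each row $(a,\lambda,\beta)$ of the matrix can be written as $\sum_\Lambda x_{\delta,j,k}V_{\delta,j,k}$, with coefficients that depend on the row and satisfy
$$
|x_{\delta,j,k}|\le\exp\bigl(C_3H/v-\mu\,w\cdot(\delta-\beta)-k\bigr).
$$
\end{lemma}

\begin{proof}
Put $\varepsilon_i=\tau-r_i$, $z=z_a+L_0$ and $\zeta=L_1-\tau L_0$. Then
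$$
c_a^h(1+t)^h=\exp\bigl((h_0+\tau h_1)z+h_1\zeta\bigr),\qquad u_i+L_1-r_iL_0=\zeta+(u_i+\varepsilon_iL_0).
$$
So, at $(P,Q)=(r,\mathbf 1)$, the coefficient of $u^\beta$ in \eqref{EqnSeries} is
\begin{equation}\label{EqnExpand}
\sum_{\delta\ge\beta}\binom{\delta}{\beta}\varepsilon^{\delta-\beta}L_0^{|\delta-\beta|}\,\Phi_{\delta,h,\gamma}(z,\zeta),
\end{equation}
where $\Phi_{\delta,h,\gamma}$ is the entire function of two variables given by
$$
\Phi_{\delta,h,\gamma}(z,\zeta)=\binom{\gamma}{\delta}\zeta^{|\gamma-\delta|}\exp\bigl((h_0+\tau h_1)z+h_1\zeta\bigr).
$$
Only indices with $\delta\le\gamma$ contribute, and these satisfy $w\cdot\delta\le H$.

Let $R=1+n(|y_1|+|y_2|)$. Define $V_{\delta,j,k}(h,\gamma)$ as $(eR)^k$ times the coefficient of $z^k\zeta^j$ in $\Phi_{\delta,h,\gamma}$. By \eqref{EqnSizes},
$$
|V_{\delta,j,k}(h,\gamma)|\le 2^{|\gamma|}\exp\bigl(eR\,|h_0+\tau h_1|+h_1\bigr)\le\exp(C_2H/v).
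$$
Substitute the Taylor series of $\Phi_{\delta,h,\gamma}$ in \eqref{EqnExpand}; the resulting series converges uniformly on the polydisc $|t_0|,|t_1|\le 1/2$. Taking the coefficient of $t^\lambda$ gives the required expansion, with
$$
x_{\delta,j,k}=\binom{\delta}{\beta}\varepsilon^{\delta-\beta}(eR)^{-k}\,[t^\lambda]\left(L_0^{|\delta-\beta|}(z_a+L_0)^k(L_1-\tau L_0)^j\right).
$$
This coefficient vanishes when $j>|\lambda|$, so only triples in $\Lambda$ are needed.

On the polydisc we have $|L_0|,|L_1|\le\log 2<1$ and $|z_a+L_0|\le R$. Cauchy's inequality and \eqref{EqnGood} give
$$
|x_{\delta,j,k}|\le 2^{|\delta|+|\lambda|}(1+|\tau|)^j\exp\bigl(-\mu\,w\cdot(\delta-\beta)-k\bigr).
$$
Finally, $|\delta|$, $|\lambda|$ and $j$ are all at most $H/v$.
\end{proof}

\subsection{The size of the determinant}

\begin{lemma}\label{LemmaUpper}
As $H\to\infty$ we have
$$
\frac{\log|\Delta(p,q)|}{NH}\le(1-\theta)-\mu\theta(\rho^2-1)+\frac{1+\mu+C_2+C_3}{v}+o(1).
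$$
\end{lemma}

\begin{proof}
Expand $\Delta(r,\mathbf 1)$ by multilinearity using Lemma \ref{LemmaRows}. The expansion converges absolutely, and the terms with a repeated label vanish. Hence
\begin{equation}\label{EqnSum}
|\Delta(r,\mathbf 1)|\le N!\,\exp\left(\frac{(C_2+C_3)NH}{v}+\mu B\right)\sum\ \prod_{\text{rows}}\exp(-\mu\,w\cdot\delta-k),
\end{equation}
where the sum is over the assignments of distinct labels $(\delta,j,k)\in\Lambda$ to the rows.

The number of labels with both $w\cdot\delta\le\theta\rho^2H$ and $k\le2\mu H$ is at most
$$
\left(\frac Hv+1\right)(2\mu H+1)\,M(\theta\rho^2).
$$
By \eqref{EqnCount} this is asymptotic to $2\mu v(m+1)(m+2)\rho^{2m}N/n^2$, so by \eqref{EqnM} it is at most $N/v$ for large $H$. Since $\theta\rho^2<1$, every other label satisfies $\mu\,w\cdot\delta+k/2\ge\mu\theta\rho^2H$. Therefore each product in \eqref{EqnSum} is at most
$$
\exp\bigl(-(1-1/v)\mu\theta\rho^2NH\bigr)\prod_{\text{rows}}e^{-k/2}.
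$$
The sum of the last product over all assignments is at most $\bigl(\sum_\Lambda e^{-k/2}\bigr)^N$. Both $N$ and $\sum_\Lambda e^{-k/2}$ grow polynomially in $H$, so this factor and $N!$ are at most $\exp(o(NH))$. Using $B\le\theta NH$ we obtain
$$
\frac{\log|\Delta(r,\mathbf 1)|}{NH}\le-\mu\theta(\rho^2-1)+\frac{\mu+C_2+C_3}{v}+o(1).
$$
To conclude, note that $\log q_i\le w_i$, so \eqref{EqnDegree} and \eqref{EqnB} give
\[
\log|\Delta(p,q)|-\log|\Delta(r,\mathbf 1)|\le NH-B\le(1-\theta+1/v)NH.\qedhere
\]
\end{proof}

\section{The main result and its consequences}\label{SecEnd}

\subsection{Combining the two bounds}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Suppose that \eqref{EqnMain} has infinitely many solutions. Comparing Lemmas \ref{LemmaLower} and \ref{LemmaUpper} and letting $H\to\infty$, we find that the number $\eta$ of \eqref{EqnEta} satisfies
$$
\eta\le\frac{1+\mu+\kappa+C_1+C_2+C_3}{v}.
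$$
The integer $v\ge 2$ in Paragraph \ref{SecParam} was arbitrary, and neither $\eta$ nor the numerator depends on it. This contradicts $\eta>0$, so the number of solutions is finite. Taking $S=\emptyset$ gives $\mu(\tau)\le 2$, and equality follows from Dirichlet's theorem.
\end{proof}

\subsection{Consequences for rational powers}

\begin{proof}[Proof of Corollary \ref{CoroPowers}]
If $a^t$ and $b^t$ were rational, then Theorem \ref{ThmMain} with $F=\Q$, $\tau=t$, $y_1=\log a$ and $y_2=\log b$ would give $\mu(t)=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CoroGaps}]
The expansion of $t$ in base $g$ has infinitely many non-zero digits and arbitrarily long runs of zeros, so $t$ is irrational. Choose $\epsilon>0$ such that $n_{k+1}-1\ge(3/2+\epsilon)n_k$ for infinitely many $k$. For such a $k$, write the $k$-th partial sum of the series as $p/q$ in lowest terms. Then $q$ divides $g^{n_k}$. If $S$ is the set of prime divisors of $g$, we have $[pq]_S\ge q$ and
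$$
\left|t-\frac pq\right|\le g^{1-n_{k+1}}\le q^{-3/2-\epsilon}\le\frac{[pq]_S^{1/2}}{q^{2+\epsilon}}.
$$
The partial sums are distinct, so Theorem \ref{ThmMain} shows that $a^t$ and $b^t$ cannot both be rational.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CoroDichotomy}]
Suppose that (ii) fails for some $t\in\C-\Q$. Put $\tau=\log b/\log a$, $y_1=\log a$ and $y_2=t\log a$. Then $\tau$ is real and irrational, $y_1,y_2$ are linearly independent over $\Q$, and the numbers \eqref{EqnFour} are $a,a^t,b,b^t\in\Q$. Theorem \ref{ThmMain} gives (i).
\end{proof}

\section{Remarks on the remaining cases}

\subsection{Exponent two}
With $S=\emptyset$, the approximations that Dirichlet's theorem provides for every $\tau$ correspond to equality in \eqref{EqnExcess}. The choice \eqref{EqnEta} needs strict inequality. So the argument stops exactly short of the rational case of Conjecture \ref{Conj4} for all real $\tau$.

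\subsection{Larger number fields}
The hypothesis on $F$ is used only at the end of the proof of Lemma \ref{LemmaLower}. For a general number field one would have to bound all the conjugates of $\Delta(p,q)$. The conjugates of the points $c_a$ need not lie on the curve $z\mapsto(e^z,e^{\tau z})$, so Lemma \ref{LemmaUpper} does not apply to them. This is why our corollaries assert irrationality and not transcendence.

\end{document}
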